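\documentclass{amsart}
\usepackage{amssymb,amsmath,amscd}

\numberwithin{equation}{section}
\newtheorem{theorem}[equation]{Theorem}
\newtheorem{prop}[equation]{Proposition}
\newtheorem{lemma}[equation]{Lemma}
\newtheorem{cor}[equation]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[equation]{Definition}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\A}{\mathbb{A}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\Gm}{\mathbb{G}_m}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\cY}{\mathcal{Y}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\Nm}{\mathrm{N}}
\newcommand{\SH}{\mathrm{SH}}
\newcommand{\KGL}{\mathrm{KGL}}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Th}{Th}
\DeclareMathOperator{\Sym}{Sym}
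\newcommand{\sss}{\par\medskip\noindent\refstepcounter{equation}{\bfseries(\theequation)}\ }

\title[The $C_1$ conjecture for henselian fields]{The $C_1$ conjecture for henselian fields with non-divisible value group}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $K$ be a henselian valued field of residue characteristic zero whose value group is not divisible. We prove the $C_1$ conjecture for $K$, with no further assumption on the residue field: if $K$ is $C_1$, then every smooth proper rationally connected $K$-variety has a rational point. Unless $K$ is elementarily equivalent to $\C((t))$, the same holds for every smooth proper variety with trivial coherent cohomology. The key step is to show that, over fields of characteristic zero, the divisibility of coherent Euler characteristics by the index can be tested on hypersurfaces. We prove this by using motivic homotopy theory to turn a variety without rational points into an anisotropic form.
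\end{abstract}

\maketitle

\section{Introduction}\label{sec-intro}

Let $K$ be a field of characteristic zero. It is called $C_1$ if every form over $K$ of degree $d$ in more than $d$ variables has a non-trivial zero. The $C_1$ conjecture of Lang, Manin and Koll\'ar asserts that every smooth proper rationally connected variety over such a field has a rational point. In dimension at most two this follows from classification; see the survey \cite{CT}. In arbitrary dimension, the conjecture and its analogue in positive characteristic have been proved for particular families of fields. These include function fields of curves over algebraically closed fields and their completions \cite{GHS,dJS,CT}, finite fields \cite{Esnault}, and function fields of real curves without real points \cite{Wu}. These proofs use the specific structure of the field rather than the $C_1$ property. To treat a field of which we only know that it is $C_1$, we need a way to pass from hypersurfaces to arbitrary varieties.

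Coherent cohomology gives partial information about rational points. Esnault, Levine and Wittenberg showed that the index of a proper $\C((t))$-scheme divides the Euler characteristic of each of its coherent sheaves \cite{ELW}. Kesteloot and Nicaise proved that a $\C((t))$-variety with trivial coherent cohomology has specialization index one \cite{KN}, and asked which further conditions would produce a rational point. Some condition is needed, because of Lafon's Enriques surface without $\C((t))$-points \cite{Lafon}. For henselian fields of residue characteristic zero with \emph{divisible} value group, Kartas proved that the existence of points on all rationally connected varieties lifts from the residue field \cite{Kartas}. Related transfer principles are obtained in \cite{GK}.

In this paper we settle the case of a \emph{non-divisible} value group. Our main result (Theorem \ref{thm-main}) states that the $C_1$ conjecture holds for every field $K$ that carries a henselian valuation with residue characteristic zero and non-divisible value group. The residue field and the rank of the valuation are arbitrary. We prove more: if such a field $K$ is $C_1$, then either $K$ is elementarily equivalent to $\C((t))$, or \emph{every} smooth proper $K$-variety with trivial coherent cohomology has a rational point. Thus, among these fields, examples like Lafon's exist only over those that have the same first-order theory as $\C((t))$.

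The proof rests on a statement that involves no valuations (Theorem \ref{thm-euler}). Let $k$ be a field of characteristic zero whose finite extensions have degree a power of a prime $p$. Suppose that every form over $k$ of degree $p^am$, with $m$ prime to $p$, in more than $p^a$ variables has a non-trivial zero. Then the index of every proper $k$-scheme divides all of its coherent Euler characteristics. In particular, Wittenberg's strong $C_1^0$ property \cite{Wittenberg} can be tested on hypersurfaces in characteristic zero. To prove this, we start from a variety without rational points whose Euler characteristic is prime to $p$, and kill it in the stable motivic homotopy category, as in the isotropic categories of Vishik \cite{Vishik} and Tanania \cite{Tanania}. We deduce from the motivic Snaith theorem that the Euler class of a certain sum of line bundles on a projective space then vanishes. A null-homotopy of this class yields an anisotropic form with too many variables.

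The paper is organized as follows. In Section \ref{sec-forms}, we determine what the $C_1$ property imposes on the residue field and the value group. Section \ref{sec-euler} contains the vanishing theorem for Euler classes. In Section \ref{sec-index}, we convert it into a statement about forms and prove Theorem \ref{thm-euler}. In Section \ref{sec-main}, we combine this theorem with the fixed point method of \cite{KN} to prove Theorem \ref{thm-main}.

\subsection*{Notation and terminology}

\sss All fields, including residue fields, have characteristic zero, except for the coefficient field $\overline{\mathbb{F}}_p$ in Section \ref{sec-main}. Valuations may have any rank. A form is \emph{anisotropic} if it has positive degree and no non-trivial zero. For a prime $p$ and an integer $d\neq 0$, we write $d_p$ for the largest power of $p$ that divides $d$. The \emph{index} $\iota(X)$ of a scheme of finite type over a field is the greatest common divisor of the degrees of its closed points.

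\sss We call a variety $X$ \emph{acyclic} if it is smooth, proper and geometrically connected, and $H^i(X,\cO_X)=0$ for all $i>0$. Rationally connected varieties are understood to be smooth, proper and geometrically rationally connected. They are acyclic. Both properties are birational invariants of smooth proper varieties. By Chow's lemma and resolution of singularities, it is therefore enough to look for rational points on the projective ones.

\sss \label{sss-norm} A field $k$ is \emph{$p$-special} if the degree of every finite extension of $k$ is a power of $p$. If $k$ is $p$-special and not algebraically closed, it has a cyclic extension $k'$ of degree $p$. Given such an extension, we denote by $\Nm$ its norm form. We set $\Nm_1=\Nm$ and $\Nm_{b+1}=\Nm(\Nm_b,\ldots,\Nm_b)$, using $p$ disjoint sets of variables. The form $\Nm_b$ has degree $p^b$ and $p^b$ variables. It is anisotropic over every extension of $k$ that does not contain a copy of $k'$.

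\section{Forms over valued fields}\label{sec-forms}

\begin{definition}[The property $H_p$]
A $p$-special field \emph{satisfies $H_p$} if every anisotropic form of degree $d$ over it has at most $d_p$ variables.
\end{definition}

\sss This condition is stronger than $C_1$. We will show that it holds for the residue field of a $C_1$ field as soon as the value group is not divisible. The arguments develop the ones that Ax used to construct a field of cohomological dimension one that is not $C_1$ \cite{Ax}. For an ordered abelian group $\Gamma$, we denote by $\cP(\Gamma)$ the set of primes $\ell$ such that $\Gamma\neq \ell\Gamma$.

\begin{lemma}\label{lem-count}
Let $(K,v)$ be a valued field with residue field $k$ and value group $\Gamma$, and assume that $K$ is $C_1$. If there is an anisotropic form over $k$ of degree $d$ in $n$ variables, then
$$n\cdot[\Gamma:d\Gamma]\leq d.$$
In particular, $[\Gamma:\ell^c\Gamma]=\ell^c$ for all $\ell\in\cP(\Gamma)$ and $c\geq 0$.
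\end{lemma}
\begin{proof}
Lift the form to a form $f$ over the valuation ring. For every non-zero $x\in K^n$, we have $v(f(x))=d\min_i v(x_i)$. If $c_1,\ldots,c_r\in K^\times$ have distinct valuations modulo $d\Gamma$, it follows that the form $\sum_j c_jf(x^{(j)})$ in $nr$ variables is anisotropic. Hence $nr\leq d$. Taking $f=x^\ell$ gives $[\Gamma:\ell\Gamma]\leq \ell$, and the last assertion follows because $\Gamma$ is torsion free.
\end{proof}

\begin{prop}\label{prop-residue}
In the situation of Lemma \ref{lem-count}, assume that $\Gamma$ is not divisible. Then either $k$ is algebraically closed, or there is a prime $p\notin\cP(\Gamma)$ such that $k$ is $p$-special and satisfies $H_p$.
\end{prop}
\begin{proof}
Assume that $k$ is not algebraically closed, and fix $\ell\in\cP(\Gamma)$. Let $\cD_n$ be the set of degrees of anisotropic forms over $k$ in $n$ variables. A product of such forms is again anisotropic. Thus $\cD_n$ is closed under addition, and it contains all sufficiently large multiples of its greatest common divisor.

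By Lemma \ref{lem-count}, no power of $\ell$ lies in $\cD_2$. So some prime $p$ divides all the elements of $\cD_2$. The degree of every non-trivial finite extension of $k$ lies in $\cD_2$, as one sees by homogenizing the minimal polynomial of a primitive element. Therefore the fixed field of a Sylow $p$-subgroup of the absolute Galois group is $k$ itself, which means that $k$ is $p$-special. Lemma \ref{lem-count}, applied to $\Nm$, shows that $p\notin \cP(\Gamma)$.

Now let $d\in\cD_n$. The forms $\Nm_b$ show that $\cD_n$ contains all large powers of $p$, so that its greatest common divisor divides $d_p$. Hence $d_p\ell^c\in\cD_n$ for large $c$, and Lemma \ref{lem-count} gives $n\ell^c\leq d_p\ell^c$.
\end{proof}

\sss \label{sss-regular} A non-zero ordered abelian group $\Gamma$ is \emph{regular} if $\Gamma/\Delta$ is divisible for every non-zero convex subgroup $\Delta$. We will use the following results of Robinson and Zakon \cite{RZ}; see \cite{Conrad} for this form of the definition. A regular group with a smallest positive element is elementarily equivalent to $\Z$. Two regular groups without a smallest positive element are elementarily equivalent if they have the same finite index $[\Gamma:\ell\Gamma]$ for every prime $\ell$.

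\begin{prop}\label{prop-regular}
Let $(K,v)$ be a valued field whose value group $\Gamma$ is not divisible. If $K$ is $C_1$, then $v$ has a coarsening whose value group is regular and not divisible.
\end{prop}
\begin{proof}
Let $\Delta$ be a convex subgroup of $\Gamma$. Since $\Gamma/\Delta$ is torsion free, Lemma \ref{lem-count} implies that $\cP(\Gamma)$ is the disjoint union of $\cP(\Delta)$ and $\cP(\Gamma/\Delta)$. Suppose that $\Gamma/\Delta$ is not divisible. By Proposition \ref{prop-residue}, the residue field of the corresponding coarsening of $v$ is $p$-special for some $p$. This field has a valuation with value group $\Delta$, and thus an extension of degree $\ell$ for every $\ell\in\cP(\Delta)$. So $\cP(\Delta)$ has at most one element.

For $\ell\in\cP(\Gamma)$, let $\Delta_\ell$ be the largest $\ell$-divisible convex subgroup. The quotient $\Gamma/\Delta_\ell$ is not $\ell$-divisible, so that $\cP(\Delta_\ell)$ has at most one element. If $\Delta_\ell\subsetneq\Delta_{\ell'}$, then $\cP(\Delta_\ell)\subsetneq\cP(\Delta_{\ell'})$, because only the second set contains $\ell$. Hence there are at most two distinct groups among the $\Delta_\ell$. Let $\Delta$ be the largest one. Every convex subgroup $\Delta'\supsetneq\Delta$ satisfies $\cP(\Delta')=\cP(\Gamma)$, so that $\Gamma/\Delta'$ is divisible. Thus $\Gamma/\Delta$ is regular and not divisible.
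\end{proof}

\section{A vanishing theorem for Euler classes}\label{sec-euler}

\sss \label{sss-setup} Throughout this section, $k$ is a field that is not formally real, and $k'$ is a cyclic extension of $k$ of prime degree $p$. We fix a smooth projective $k$-scheme $Y$ such that $\Spec k'$ is a connected component of $Y$ and the Euler characteristic
$$\chi:K_0(Y)\to\Z$$
is surjective. Our aim is to show that, after killing $Y$, the Euler class of $\cO(p)^{\oplus c}\oplus\cO(1)^{\oplus s}$ on $\PP^{pc+s}$ vanishes for suitable $c$ and $s$.

\sss For a $k$-scheme $S$ of finite type, let $\mathrm{H}(S)$ and $\SH(S)$ be the unstable and stable motivic homotopy $\infty$-categories. We refer to \cite{MV,Hoyois} for their basic properties, including localization and homotopy purity. We write $\one$ for the sphere spectrum, and we omit from the notation both $\Sigma^\infty$ and the pullback from $k$ to $S$. If $f$ is smooth, $f_\sharp$ denotes the left adjoint of $f^*$. For a vector bundle $E$ on $S$, the Thom space $\Th(E)=E/(E\setminus 0)$ is invertible in $\SH(S)$. The zero section, or any other section, defines the \emph{Euler class}
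$$e(E):\one\to\Th(E).$$
We have $e(E\oplus E')=e(E)\wedge e(E')$, and $e(E)=0$ if $E$ has a nowhere vanishing section.

\sss \label{sss-finite} The compact objects of $\SH(k)$ are dualizable \cite{Riou}. Let $\cC$ be a set of compact objects, and let $\langle\cC\rangle$ be the thick tensor ideal of compact objects that it generates. Localization away from $\cC$ is given by smashing with an idempotent commutative algebra $\one/\cC$. A morphism between compact objects vanishes after smashing with $\one/\cC$ if and only if it factors through an object of $\langle\cC\rangle$; see \cite[Theorem 4.1]{BF}. By adjunction, if $E$ is a vector bundle on $\PP^n$ and $e(E)\wedge(\one/\cC)=0$, then $e(E)$ factors through $\Th(E)\wedge Q$ for some $Q\in\langle\cC\rangle$.

We say that a morphism $\varphi$ in $\SH(S)$ is \emph{nilpotent on} an object $Q$ of $\SH(k)$ if $\varphi^{\wedge j}\wedge \mathrm{id}_Q=0$ for some $j>0$.

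\begin{lemma}\label{lem-nil}
The objects on which $\varphi$ is nilpotent form a thick tensor ideal. Nilpotence on a given object can be checked Zariski locally on $S$.
\end{lemma}
\begin{proof}
The objects of $\SH(S)$ that are killed by a smash power of $\varphi$ form a thick tensor ideal \cite[Proposition 2.12]{Balmer}. This gives the first assertion. By Mayer--Vietoris, the pullback of $Q$ to $S$ lies in the thick subcategory generated by the objects $j_\sharp j^*Q$, where $j$ runs over the inclusions of the intersections of members of a finite open cover. The second assertion now follows from the projection formula.
\end{proof}

\sss \label{sss-negligible} We set $A=\one/\{Y_+\}$. Call a closed subset $Z$ of a smooth $k$-scheme $W$ \emph{negligible} if all of its residue fields contain a copy of $k'$. For instance, the zero locus of $\Nm_b$ in $\PP^{p^b-1}$ is negligible, by \eqref{sss-norm}. Over a field that contains $k'$, the sphere is a retract of $Y_+$, so that $A$ vanishes. Since vanishing can be checked on residue fields \cite[Proposition B.3]{BH}, the pullback of $A$ to $Z$ is zero. Let $j$ be the inclusion of $W\setminus Z$. By localization, $j_\sharp j^*M\to M$ is an equivalence for every $A$-module $M$ in $\SH(W)$. In particular, removing $Z$ from $W$ does not change $A\wedge W_+$, over any base over which $W$ is smooth.

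\sss \label{sss-nu} Let $L$ be a line bundle on a smooth $k$-scheme $S$. The norm form defines a morphism of $S$-schemes $\Nm:L^{\oplus p}\to L^{\otimes p}$. Let $D$ be the inverse image of the zero section. We get morphisms
$$\Th(L^{\oplus p})\longleftarrow L^{\oplus p}/(L^{\oplus p}\setminus D)\stackrel{\Nm}{\longrightarrow}\Th(L^{\otimes p}).$$
The first one becomes an equivalence after smashing with $A$, because $D\setminus 0$ is negligible. This defines a morphism of invertible $A$-modules
$$\nu_L:A\wedge\Th(L^{\oplus p})\to A\wedge\Th(L^{\otimes p}),\qquad \nu_L\circ e(L^{\oplus p})=e(L^{\otimes p}).$$
Zariski locally on $S$, it is the pullback of the morphism $\nu$ attached to the trivial line bundle on $\Spec k$.

Let $G$ be the Weil restriction of $\Gm$ from $k'$ to $k$, and let $Q_0\in \SH(k)$ be the cofiber of $\Nm:G_+\to(\Gm)_+$. The cofiber of $\nu$ is a shift of $A\wedge Q_0$. We set
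$$R=\one/\{Y_+,Q_0\}.$$
This is an $A$-algebra, and all the morphisms $\nu_L$ become equivalences after smashing with $R$. For a Nisnevich sheaf of spaces $F$ on smooth $k$-schemes, we write $R[F]=R\wedge F_+$, and we denote by $\varepsilon:R[F]\to R$ the augmentation. The functor $R[-]$ preserves colimits and takes products to tensor products of $R$-modules.

Finally, we set $T=G/\Gm$. The next two results are modelled on the splitting of $B\mu_p$ in $K(1)$-local homotopy theory (compare \cite{CSY}), with $T$ playing the role of $B\mu_p$.

\begin{lemma}\label{lem-idempotent}
There is an idempotent $u\in\pi_{0,0}R[T]$ with $\varepsilon(u)=1$ such that $\varepsilon$ induces an equivalence $R[T][u^{-1}]\simeq R$.
\end{lemma}
\begin{proof}
By Hilbert's Theorem 90, we may identify $T$ with the kernel of $\Nm:G\to\Gm$. Let $\overline{P}$ be the space of lines in $k'\oplus k$, with coordinates $(x:z)$, and let $\overline{H}$ be the hyperplane $z=0$. Let $P$ and $H$ be obtained from $\overline{P}$ and $\overline{H}$ by removing the negligible set $\{\Nm(x)=z=0\}$. The torus $T$ acts on $P$ by multiplication on $x$. This action preserves $H$ and the morphism
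$$g=\Nm(x)/z^p:P\to\PP^1.$$
For $a\in\{0,1\}$, we have a commutative square whose bottom arrow is an equivalence:
$$\begin{CD}
P/H @>>> P/(P\setminus g^{-1}(a))\\
@VVV @VVV\\
\PP^1/\{\infty\} @>>> \PP^1/(\PP^1\setminus\{a\}).
\end{CD}$$

First take $a=0$. Up to negligible sets, the top arrow is the equivalence $\overline{P}/\overline{H}\to\overline{P}/(\overline{P}\setminus\{(0:1)\})$. By excision, the right arrow is $\Nm:\A^p/G\to\A^1/\Gm$. Both become equivalences after smashing with $R$, and therefore so does the left arrow.

Now take $a=1$. The morphism $g$ is smooth along $g^{-1}(1)=T$. Homotopy purity identifies the right arrow with the projection $T_+\wedge S^{2,1}\to S^{2,1}$. Since purity is natural for transversal morphisms of smooth pairs, the action of $T$ corresponds to translation on the factor $T_+$. Set $M=\Sigma^{-2,-1}R\wedge(P/H)$, and let $\alpha:R[T]\otimes_RM\to M$ be the action. The top arrow gives a morphism $u:M\to R[T]$ that commutes with the actions up to homotopy, and $\varepsilon\circ u$ is an equivalence by the case $a=0$.

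Use this equivalence to identify $M$ with $R$. Then $u$ is an element of $\pi_{0,0}R[T]$ with $\varepsilon(u)=1$, and multiplication by $u$ on $R[T]$ is homotopic to $u\circ\alpha$. Composing with $\varepsilon$, we find that $\alpha=\varepsilon$. Thus multiplication by $u$ is the projector $u\circ\varepsilon$, which proves the lemma.
\end{proof}

\begin{prop}\label{prop-Pinfty}
The augmentation $R[\PP^\infty]\to R$ is an equivalence.
\end{prop}
\begin{proof}
The bundle $\cO(-1)$ defines a motivic equivalence $\PP^\infty\simeq B\Gm$ \cite[\S4]{MV}, which makes $\PP^\infty_+$ a commutative ring spectrum. Let $\beta\in\pi_{2,1}(\PP^1_+)$ be the inclusion of the fiber of the augmentation. We use the same letter for its image in $\PP^\infty_+$.

\emph{Step 1: $\beta$ is nilpotent in $R[B\Gm]$.} Let $\KGL$ be the algebraic $K$-theory spectrum. Since $Y$ is smooth and projective, $\pi_{0,0}(\KGL\wedge Y_+)$ is isomorphic to $K_0(Y)$, and the map to $\pi_{0,0}\KGL=\Z$ is $\chi$ \cite{Jin}. By \eqref{sss-setup}, the unit of $\KGL$ factors through $\KGL\wedge Y_+$. Hence the ring spectrum $R\wedge\KGL$ is zero. The motivic Snaith theorem \cite{GS,SO} states that $\PP^\infty_+[\beta^{-1}]\simeq\KGL$. It follows that $R[B\Gm][\beta^{-1}]=0$. As the sphere is compact, $\beta$ is nilpotent.

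\emph{Step 2: the image of $u$ in $R[B\Gm]$ equals $1$.} Here $T\to B\Gm$ is the homomorphism that classifies the extension $G\to T$. The torus $T$ is the complement of a negligible set in the space $\PP^{p-1}$ of lines in $k'$. So $R[T]=R[\PP^{p-1}]$, and the map to $R[B\Gm]$ is induced by $\PP^{p-1}\subset\PP^\infty$.

For $0\leq j<p$, let $m_j:(\PP^1)^j\to\PP^j$ be the multiplication of binary linear forms, and let $b_j\in\pi_{2j,j}(\PP^j_+)$ be the image of $\beta^{\wedge j}$ under $m_j$. The image of $b_j$ in $\PP^\infty_+$ is $\beta^j$. Its image in $\PP^j/\PP^{j-1}\simeq S^{2j,j}$ is an element $\gamma_j$ of $\pi_{0,0}\one$, which is the Grothendieck--Witt ring $GW(k)$ by Morel's theorem \cite{Morel}. Looking at Chow groups, we see that $\gamma_j$ has rank $\pm\deg m_j=\pm j!$, which is prime to $p$.

The trace of the identity of $(\Spec k')_+$ is an element of $GW(k)$ of rank $p$ that vanishes in $\pi_{0,0}R$. Since $k$ is not formally real, the elements of rank zero in $GW(k)$ are nilpotent \cite[Chapter VIII]{Lam}. Therefore each $\gamma_j$ is invertible in $\pi_{0,0}R$. By induction on the cells, $b_0,\ldots,b_{p-1}$ is a basis of the $R$-module $R[\PP^{p-1}]$. As $\varepsilon(1-u)=0$, the element $1-u$ is a linear combination of $b_1,\ldots,b_{p-1}$. Its image in $R[B\Gm]$ is thus a multiple of $\beta$. This image is both idempotent and nilpotent, so it is zero.

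\emph{Step 3: the $p$-th power map of $B\Gm$ induces an automorphism of $R[B\Gm]$.} The sequence $1\to\Gm\to G\to T\to 1$ is exact for the Zariski topology. So the Nisnevich classifying space $BG$ is the homotopy quotient of $B\Gm$ by $T$. By Lemma \ref{lem-idempotent} and Step 2,
$$R[BG]\simeq R[B\Gm]\otimes_{R[T]}R\simeq R[B\Gm][u^{-1}]\simeq R[B\Gm].$$
In other words, the inclusion $\Gm\to G$ induces an equivalence $R[B\Gm]\to R[BG]$. The norm induces an equivalence $R[G]\to R[\Gm]$, by the definition of $R$. Applying the bar construction, we get an equivalence $R[BG]\to R[B\Gm]$. The composition $\Gm\to G\to\Gm$ is the $p$-th power map, which proves the claim.

\emph{Step 4.} Let $q=p^b$. The form $\Nm_b$ trivializes $\cO(q)$ outside a negligible subset of $\PP^{q-1}$. Hence the composition of $R[\PP^{q-1}]\to R[B\Gm]$ with the $q$-th power map vanishes on the fiber of $\varepsilon$. By Step 3, the same is true for $R[\PP^{q-1}]\to R[B\Gm]$ itself. This holds for all $b$, so every morphism from a compact object to the fiber of $R[\PP^\infty]\to R$ is zero. This fiber therefore vanishes.
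\end{proof}

\begin{prop}\label{prop-nilpotent}
There is an integer $s>0$ such that $R\wedge e(\cO(1)^{\oplus s})=0$ in $\SH(\PP^n)$ for all $n$.
\end{prop}
\begin{proof}
Let $\pi:\PP^n\to\Spec k$ be the structural morphism. For $j\in\Z$, set
$$M_j^n=R\wedge\pi_\sharp\left(\Th(\cO(1))^{\wedge j}\right),\qquad M_j=\operatorname{colim}_nM_j^n.$$
The inclusion of a rational point in $\PP^n$, or equivalently of a standard affine chart, gives morphisms $i_j^n:\Sigma^{2j,j}R\to M_j^n$ and $i_j:\Sigma^{2j,j}R\to M_j$. The complement of the zero section of $\cO(1)$ is $\A^{n+1}\setminus 0$. The bundle $\cO(1)$ is trivial on it, and $\A^\infty\setminus 0$ is contractible. So we have cofiber sequences
\begin{equation}\label{eq-gysin}
\Sigma^{2j,j}R\stackrel{i_j}{\longrightarrow}M_j\longrightarrow M_{j+1}
\end{equation}
in which the second arrow is induced by $e(\cO(1))$. By Proposition \ref{prop-Pinfty}, we have $M_0=R$ and $M_1=0$. By compactness, there is a power $q>1$ of $p$ such that $i_1^{q-1}=0$. We set $s=q-1$.

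In $\SH(\PP^{s})$, we have equivalences
$$R\wedge\Th(\cO(1))^{\wedge q}\simeq R\wedge\Th(\cO(q))\simeq\Sigma^{2,1}R.$$
The first is obtained by iterating the equivalences $\nu_L$. The second follows from \eqref{sss-negligible}, because $\cO(q)$ is trivial outside a negligible set. Thus
$$R\wedge\Th(\cO(1))^{\wedge(-s)}\simeq\Sigma^{-2,-1}R\wedge\Th(\cO(1))$$
in $\SH(\PP^s)$. The morphism induced by an affine chart is natural in the object of $\SH(\PP^s)$, so that $i^s_{-s}$ is isomorphic to a shift of $i_1^s=0$. Hence $i_{-s}=0$. The diagonal of $\PP^\infty$ induces a morphism $\Delta:M_{-s}\to M_{-1}^{\otimes s}$, and we find that
$$i_{-1}^{\otimes s}=\Delta\circ i_{-s}=0.$$

For $j=-1$, the sequence \eqref{eq-gysin} gives a triangle of dualizable $R$-modules
$$\Sigma^{-1}R\stackrel{\delta}{\longrightarrow}\Sigma^{-2,-1}R\stackrel{i_{-1}}{\longrightarrow}M_{-1}\stackrel{\rho}{\longrightarrow}R.$$
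The source and target of $\delta$ are invertible, so the dual $\delta^\vee$ is isomorphic to the twist of $\delta$ by an invertible module. Now $i_{-1}$ is the morphism to the cofiber of $\delta$, and $\rho^\vee$ is the morphism to the cofiber of $\Sigma^{-1}\delta^\vee$. Hence $\rho^\vee$ is isomorphic to a twist of $i_{-1}$, and it follows that $\rho^{\otimes s}=0$. Finally, $R\wedge e(\cO(1)^{\oplus s})$ is adjoint to the restriction of $\rho^{\otimes s}\circ\Delta$ to $M^n_{-s}$.
\end{proof}

\begin{cor}\label{cor-vanishing}
There are integers $c,s>0$ such that
$$A\wedge e\left(\cO(p)^{\oplus c}\oplus\cO(1)^{\oplus s}\right)=0\quad\mbox{in }\SH(\PP^{pc+s}).$$
\end{cor}
\begin{proof}
Let $s$ be as in Proposition \ref{prop-nilpotent}, and write $L=\cO(1)$. By \eqref{sss-finite}, the class $e(L^{\oplus s})$ on $\PP^s$ factors through $\Th(L^{\oplus s})\wedge Q$ for some $Q\in\langle Y_+,Q_0\rangle$. The morphism $\nu$ is nilpotent on $Y_+$ because $A\wedge Y_+=0$. It is nilpotent on $Q_0$ because a morphism between invertible objects is nilpotent on its own cofiber \cite[Proposition 2.13]{Balmer}. By Lemma \ref{lem-nil}, $\nu_L$ is nilpotent on $Q$. So there is a $c>0$ such that
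$$\psi=\nu_L^{\wedge c}\wedge e(L^{\oplus s})$$
vanishes on $\PP^s$.

On $\PP^{pc+s}$, the class in the statement equals $\psi\circ e(L^{\oplus pc})$, by \eqref{sss-nu}. Choose complementary linear subspaces $\PP^{pc-1}$ and $\PP^s$, and let $U_1$ and $U_2$ be their respective complements. The scheme $U_1$ is a vector bundle over $\PP^s$, and $L|_{U_1}$ is pulled back from $\PP^s$. Thus $\psi$ vanishes on $U_1$. The bundle $L^{\oplus pc}$ has a nowhere vanishing section on $U_2$, so that its Euler class factors through $\PP^{pc+s}/U_2=U_1/(U_1\cap U_2)$. By adjunction, the composition with $\psi$ is zero.
\end{proof}

\section{Euler characteristics and anisotropic forms}\label{sec-index}

\sss In this section, we deduce the existence of anisotropic forms from Corollary \ref{cor-vanishing}. We are free to replace $\PP^n$ by $\PP^{n+s}$ while adding $s$ copies of $\cO(1)$ to our bundle. This freedom allows us first to remove $A$, and then to return from the stable to the unstable category.

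In the next two lemmas we keep the setting of \eqref{sss-setup} and assume that $Y(k)=\emptyset$. We fix a bundle $E=\bigoplus_i\cO(d_i)$, and use the same notation on projective spaces of all dimensions. We call an open subset of $\PP^n$ \emph{full} if it contains $\PP^n(k)$. Every full open subset contains one of the form $\{\Phi\neq 0\}$ with $\Phi$ an anisotropic form. To see this, define its complement by forms of equal degree and substitute these into $\Nm_b$, setting the remaining variables equal to zero.

\begin{lemma}\label{lem-open}
If $A\wedge e(E)=0$ in $\SH(\PP^n)$, then there are an integer $s$ and a full open subset $U$ of $\PP^{n+s}$ such that $e(E\oplus\cO(1)^{\oplus s})=0$ in $\SH(U)$.
\end{lemma}
\begin{proof}
Embed $Y$ in the space of lines of a vector space $V$, and let $C\subset V$ be the affine cone over $Y$. Then $C(k)=\{0\}$. Consider the morphism
$$\tau_0:V/(V\setminus C)\to V/(V\setminus 0).$$
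After base change to $Y$, the cone $C$ contains the tautological line bundle $\lambda\subset V_Y$. The base change of $\tau_0$ therefore factors through $V_Y/(V_Y\setminus\lambda)\to V_Y/(V_Y\setminus 0)$. Locally on $Y$, this is a suspension of the Euler class of a trivial line bundle, so it is zero. By Lemma \ref{lem-nil} and the projection formula, $\tau_0$ is nilpotent on $Y_+$.

On $\PP^n$, the bundle $W=V\otimes\cO(1)$ contains a bundle of cones $C_W$ with fiber $C$. The morphism
$$\tau:W/(W\setminus C_W)\to\Th(W)$$
is locally isomorphic to $\tau_0$, so it is nilpotent on every object of $\langle Y_+\rangle$. By \eqref{sss-finite}, we have $e(E)\wedge\tau^{\wedge j}=0$ for some $j>0$.

Set $s=j\dim V$, and write the points of $\PP^{n+s}$ as $(x:y)$ with $x\in\A^{n+1}$ and $y\in V^j$. Let $U$ be the complement of $\{x=0,\ y\in C^j\}$. It is full because $C(k)=\{0\}$. The closed subset $Z=\{y\in C^j\}$ of $U$ lies in the open subset $U_1=\{x\neq 0\}$, which is the total space of $W^{\oplus j}$ over $\PP^n$. The section $(0,y)$ of $E\oplus\cO(1)^{\oplus s}$ does not vanish on $U\setminus Z$. It factors the Euler class through a morphism
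$$U/(U\setminus Z)=U_1/(U_1\setminus Z)\to\Th(E\oplus\cO(1)^{\oplus s})$$
in $\SH(U)$. Over $U_1$, the target is pulled back from $\PP^n$. Under the adjunctions for $U_1\to U$ and $U_1\to\PP^n$, this morphism corresponds to $e(E)\wedge\tau^{\wedge j}$. Hence it is zero.
\end{proof}

\begin{lemma}\label{lem-section}
Let $U$ be a full open subset of $\PP^n$ such that $e(E)=0$ in $\SH(U)$. Then, for some $s$, the bundle $E\oplus\cO(1)^{\oplus s}$ has a nowhere vanishing section on a full open subset of $\PP^{n+s}$.
\end{lemma}
\begin{proof}
We may assume that $U$ is affine. Stable homotopy classes out of a compact pointed motivic space are the colimit of the unstable ones \cite[Theorem 5.2]{Voevodsky}. So there is a trivial bundle $F_1$ on $U$ such that the inclusion
$$\Th(F_1)\to\Th(E\oplus F_1)$$
is null-homotopic as a morphism of pointed motivic spaces over $U$. Since $U$ is affine, we can choose $s$ such that $F=\cO(1)^{\oplus s}|_U$ splits as $F_1\oplus F_2$, where $F_2$ has a nowhere vanishing section. We take this section as base point of $F_2\setminus 0$.

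For every bundle $E'$ on $U$, the space $(E'\oplus F_2)\setminus 0$ is the join of $E'\setminus 0$ and $F_2\setminus 0$. It is thus equivalent to $\Th(E')\wedge(F_2\setminus 0)$, naturally with respect to inclusions of subbundles. It follows that the inclusion
\begin{equation}\label{eq-inclusion}
F\setminus 0\to(E\oplus F)\setminus 0
\end{equation}
factors in $\mathrm{H}(U)$ through the final object $U$.

Write the points of $\PP^{n+s}$ as $(x:y)$ with $y\in\A^s$. Let $U_1$ be the open subset where $x$ is non-zero and defines a point of $U$; this is the total space of $F$. Let $U_2=\{y\neq 0\}$. The union $U'=U_1\cup U_2$ is full, and $U_1\cap U_2=F\setminus 0$. Set $\mathcal{E}=E\oplus\cO(1)^{\oplus s}$ on $U'$. The section $(0,y)$ of $\mathcal{E}\setminus 0$ is defined on $U_2$. Over $U_1$, the scheme $\mathcal{E}\setminus 0$ is the pullback of $(E\oplus F)\setminus 0$, and the restriction of our section to $U_1\cap U_2$ is adjoint to \eqref{eq-inclusion}. Hence this restriction extends to $U_1$ up to homotopy. By Mayer--Vietoris, $\mathcal{E}\setminus 0$ has a section in $\mathrm{H}(U')$.

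Replace $U'$ by a full affine open subset, and let $r$ be the rank of $\mathcal{E}$. The pullback of $\mathcal{E}$ to $\mathcal{E}\setminus 0$ contains a trivial line subbundle, and an extension of vector bundles is $\A^1$-homotopic to the split extension. Composing with the section, we see that the classifying map $U'\to B\mathrm{GL}_r$ of $\mathcal{E}$ factors through $B\mathrm{GL}_{r-1}$ in $\mathrm{H}(k)$. On a smooth affine $k$-scheme, homotopy classes of maps to $B\mathrm{GL}_i$ are in natural bijection with isomorphism classes of vector bundles of rank $i$, for every $i$ (\cite{Morel}, \cite[Theorem 1]{AHW}). Therefore $\mathcal{E}$ has a trivial direct summand of rank one.
\end{proof}

\begin{theorem}\label{thm-euler}
Let $k$ be a $p$-special field of characteristic zero. The following properties are equivalent.
\begin{enumerate}
\item\label{it-H} The field $k$ satisfies $H_p$.
\item\label{it-point} Every proper $k$-scheme that carries a coherent sheaf with Euler characteristic prime to $p$ has a rational point.
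\item\label{it-index} For every proper $k$-scheme $X$ and every coherent sheaf $\mathcal{F}$ on $X$, the index $\iota(X)$ divides $\chi(X,\mathcal{F})$.
\end{enumerate}
\end{theorem}
\begin{proof}
We may assume that $k$ is not algebraically closed. By d\'evissage, Chow's lemma and resolution of singularities, $\chi(X,\mathcal{F})$ is an integral linear combination of numbers $\chi(X',\cO_{X'})$, where $X'$ is smooth and projective and admits a morphism to $X$; compare the proof of \cite[Theorem 3.1]{ELW}. So in \eqref{it-point} and \eqref{it-index} it is enough to consider the structure sheaves of smooth projective schemes.

\eqref{it-H}$\Rightarrow$\eqref{it-point}. The field $k$ is not formally real, since a sum of three squares is isotropic. Suppose that $X$ is smooth and projective, that $\chi(X,\cO_X)$ is prime to $p$, and that $X(k)=\emptyset$. Then $Y=X\sqcup\Spec k'$ is as in \eqref{sss-setup}, and $Y(k)=\emptyset$. By Corollary \ref{cor-vanishing} and Lemmas \ref{lem-open} and \ref{lem-section}, there are $c,s>0$ and an anisotropic form $\Phi$ in $pc+s+1$ variables such that $\cO(p)^{\oplus c}\oplus\cO(1)^{\oplus s}$ has a nowhere vanishing section on $\{\Phi\neq0\}$.

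Clear denominators with a power of $\Phi$ whose degree $D$ is divisible by $p^2$. We obtain forms $f_1,\ldots,f_c$ of degree $p+D$ and $g_1,\ldots,g_s$ of degree $1+D$, in $pc+s+1$ variables, without a common non-trivial zero over $k$. Adding a new variable $x$ and the form $x^{1+D}$ increases $s$ by one, so we may assume that $p$ divides $s$.

The integer $m=(1+D/p)(1+D)$ is prime to $p$. The forms $f_i^{1+D}$ have degree $pm$, and the forms $g_j^{1+D/p}$ have degree $m$. Divide the latter into groups of $p$ and substitute each group into $\Nm$. We get a system of $r=c+s/p$ forms of degree $pm$ in $pr+1$ variables without a common non-trivial zero.

We finish with the argument of Lang and Nagata \cite{Lang,Nagata}. Substitute $\lfloor p^b/r\rfloor$ copies of the system, in disjoint sets of variables, into $\Nm_b$, and set the remaining arguments equal to zero. The result is an anisotropic form of degree $p^{b+1}m$ in $\lfloor p^b/r\rfloor(pr+1)$ variables. For large $b$ this number exceeds $p^{b+1}$, contradicting $H_p$.

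\eqref{it-point}$\Rightarrow$\eqref{it-index}. Let $X$ be smooth and projective with $\chi=\chi(X,\cO_X)\neq 0$, and set $r=\chi_p$. The coherent cohomology of $\Sym^rX$ is the $r$-th graded symmetric power of that of $X$. Hence
$$\chi(\Sym^rX,\cO)=\binom{\chi+r-1}{r}=\frac{\chi}{r}\prod_{i=1}^{r-1}\frac{\chi+i}{i}.$$
Each factor on the right is a $p$-adic unit. So $\Sym^rX$ has a rational point, and $X$ has a zero-cycle of degree $r$.

\eqref{it-index}$\Rightarrow$\eqref{it-H}. It is enough to show that every hypersurface $Z$ of degree $d$ in $\PP^{d_p}$ has a rational point. The number $\chi(Z,\cO_Z(-1))=\pm\binom{d}{d_p}$ is prime to $p$. So $Z$ has a closed point of degree prime to $p$, which is rational because $k$ is $p$-special.
\end{proof}

\begin{cor}\label{cor-test}
Let $F$ be a field of characteristic zero and let $p$ be a prime. Assume that, over every finite extension of $F$ of degree prime to $p$, every hypersurface of degree $d$ in $\PP^{d_p}$ has index prime to $p$, for all $d$. Then $\iota(X)_p$ divides $\chi(X,\mathcal{F})$ for every non-empty proper $F$-scheme $X$ and every coherent sheaf $\mathcal{F}$ on $X$.
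\end{cor}
\begin{proof}
The fixed field $k$ of a Sylow $p$-subgroup of the absolute Galois group of $F$ satisfies $H_p$, and $\iota(X_k)=\iota(X)_p$.
\end{proof}

In particular, the divisibility that was left open in \cite{ELW} over the finite extensions of $\Q_p^{\mathrm{nr}}$ holds for all proper schemes if it holds for hypersurfaces.

\section{Rational points on varieties with trivial coherent cohomology}\label{sec-main}

\sss \label{sss-KN} Let $k$ be a field, let $O$ be the henselization of $k[t]$ at $t=0$, and let $F$ be its quotient field. Fix a compatible system of roots $t^{1/b}$. Let $\cN$ be an infinite set of positive integers that is closed under taking divisors and least common multiples. We set
$$F_\cN=\bigcup_{b\in\cN}F(t^{1/b}).$$
This is a henselian field with residue field $k$, whose value group is the dense subgroup $\bigcup_{b\in\cN}\frac1b\Z$ of $\Q$.

The proof of the following result follows the strategy of \cite[\S4]{KN}, where $k$ is algebraically closed: one looks for a fixed point of the monodromy on the special fiber of a model. Over a general residue field, the fixed locus need not be rationally connected, or even geometrically connected. Theorem \ref{thm-euler} provides a rational point on it nonetheless.

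\begin{prop}\label{prop-points}
Assume either that $k$ is algebraically closed, or that $k$ is $p$-special, satisfies $H_p$, and $p\cN\subset\cN$. Then every acyclic variety $X$ over $F_\cN$ has a rational point.
\end{prop}
\begin{proof}
We may assume that $X$ is projective. It is defined over $F(t^{1/b_0})$ for some $b_0\in\cN$. Replacing $t$ by $t^{1/b_0}$ and $\cN$ by $\{b\mid bb_0\in\cN\}$, we may assume that $X$ is defined over $F$. Choose a regular projective model $\cX$ over $O$ whose special fiber is a divisor with strict normal crossings. Let $m$ be the least common multiple of the multiplicities in this divisor, and let $\cY$ be the normalization of $\cX\times_OO[t^{1/m}]$. The group scheme $\mu_m$ acts on $\cY$ over $\cX$, with $t^{1/m}$ of weight one.

The scheme $\cY$ is \'etale locally toric, so it has rational singularities. By Koll\'ar's theorem, the higher direct images of the canonical sheaf of a resolution of $\cY$ are torsion free \cite[Theorem 2.1]{Kollar}; this applies because the situation spreads out over a smooth $k$-curve. By duality, the $O[t^{1/m}]$-modules $H^i(\cY,\cO_\cY)$ are free. Since $X$ is acyclic, it follows that
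\begin{equation}\label{eq-acyclic}
H^0(\cY_k,\cO_{\cY_k})=k,\qquad H^i(\cY_k,\cO_{\cY_k})=0\ \mbox{ for }i>0.
\end{equation}

Let $b$ be the largest divisor of $m$ that lies in $\cN$. Set $r=m/b$, and let $Z$ be the fixed locus of $\mu_r$ on $\cY_k$. We claim that $Z(k)\neq\emptyset$. Let $\zeta$ be a primitive $r$-th root of unity, taken in $\C$ if $k$ is algebraically closed and in $\overline{\mathbb{F}}_p$ otherwise. In the second case $\zeta$ exists because $p\cN\subset\cN$ forces $r$ to be prime to $p$. Let $\mathfrak{p}$ be the kernel of the evaluation $x\mapsto \zeta$ on the representation ring $\Z[x]/(x^r-1)$ of $\mu_r$. This prime ideal contains $1-x^j$ only when $r$ divides $j$. Thomason's concentration theorem \cite[Th\'eor\`eme 2.1]{Thomason} then states that the pushforward
$$G_0^{\mu_r}(Z)_{\mathfrak{p}}\to G_0^{\mu_r}(\cY_k)_{\mathfrak{p}}$$
of localized Grothendieck groups of equivariant coherent sheaves is an isomorphism. The equivariant Euler characteristic of $\cO_{\cY_k}$ equals $1$, by \eqref{eq-acyclic}. So there is an equivariant coherent sheaf on $Z$ whose equivariant Euler characteristic does not lie in $\mathfrak{p}$. This shows that $Z$ is not empty, which proves the claim if $k$ is algebraically closed. In the other case, one of the eigensheaves of this sheaf has Euler characteristic prime to $p$, and the claim follows from Theorem \ref{thm-euler}.

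Let $y\in Z(k)$, and let $x$ be its image in $\cX$. There is a regular system of parameters $z_1,\ldots,z_n$ at $x$ such that
$$t=u\prod_{j=1}^hz_j^{N_j},$$
where $u$ is a unit and each $N_j$ divides $m$. Set $g=\gcd(N_1,\ldots,N_h)$. The rational function
$$w=t^{1/g}\prod_jz_j^{-N_j/g}$$
on $\cY$ satisfies $w^g=u$, so it is a unit at $y$ by normality. It has weight $m/g$ for the action of $\mu_m$. Since $y$ is fixed by $\mu_r$, this weight is divisible by $r$. Hence $g$ divides $b$, and $g\in\cN$.

Moreover, $u(x)=w(y)^g$ is a $g$-th power in $k$, so that $u$ is a $g$-th power in the henselian local ring $\cO^h_{\cX,x}$. The integers $N_j/g$ are coprime. Multiplying the $z_j$ by units, we can therefore arrange that $t=\prod_jz_j^{N_j}$ in this ring, which is the henselization of $k[z_1,\ldots,z_n]$ at the origin. The set $\cN$ contains arbitrarily large multiples of $g$, so it contains an integer $b'=\sum_ja_jN_j$ with all $a_j>0$. Consider the local $k$-algebra homomorphism
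$$\cO^h_{\cX,x}\to O[t^{1/b'}]$$
that sends $z_j$ to $t^{a_j/b'}$ for $j\leq h$ and to $0$ for $j>h$. It sends $t$ to $t$, so it is $O$-linear. It defines a point of $X$ over $F(t^{1/b'})\subset F_\cN$.
\end{proof}

\sss \label{sss-AKE} To pass to arbitrary henselian fields, we use the Ax--Kochen--Ershov theorem: two henselian valued fields of residue characteristic zero are elementarily equivalent if their residue fields and their value groups are \cite{AK,Ershov}. In each Hilbert scheme over $\Q$, the acyclic varieties form an open subset, and so do the rationally connected ones \cite[IV.3.11]{KollarBook}. The existence of rational points on all acyclic varieties is thus expressed by a set of first-order sentences, and it is preserved by elementary equivalence. The same holds for rationally connected varieties, as was also used in \cite{Kartas}.

\begin{theorem}\label{thm-main}
Let $K$ be a field that carries a henselian valuation with residue characteristic zero and non-divisible value group. The following properties are equivalent.
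\begin{enumerate}
\item\label{it-C1} The field $K$ is $C_1$.
\item\label{it-RC} Every rationally connected $K$-variety has a rational point.
\item\label{it-acyclic} Either $K$ is elementarily equivalent to $\C((t))$, or every acyclic $K$-variety has a rational point.
\end{enumerate}
\end{theorem}
\begin{proof}
\eqref{it-C1}$\Rightarrow$\eqref{it-acyclic}. A coarsening of the given valuation is again henselian of residue characteristic zero. By Proposition \ref{prop-regular}, we may assume that the value group $\Gamma$ is regular and not divisible. Let $k$ be the residue field.

Suppose that $\Gamma$ has a smallest positive element. Then $\Gamma$ is elementarily equivalent to $\Z$, and $\cP(\Gamma)$ contains all primes. By Proposition \ref{prop-residue}, $k$ is algebraically closed. So $K$ is elementarily equivalent to $\C((t))$.

Otherwise, let $\cN$ be the set of positive integers that are not divisible by $\ell^2$ for any $\ell\in\cP(\Gamma)$. The value group $\Gamma_0$ of $F_\cN$ satisfies $[\Gamma_0:\ell\Gamma_0]=\ell$ for $\ell\in\cP(\Gamma)$, and it is $\ell$-divisible for all other primes $\ell$. By Lemma \ref{lem-count} and \eqref{sss-regular}, it is elementarily equivalent to $\Gamma$. Hence $K$ is elementarily equivalent to $F_\cN$. By Proposition \ref{prop-residue}, the assumptions of Proposition \ref{prop-points} are satisfied. Now \eqref{sss-AKE} shows that every acyclic $K$-variety has a rational point.

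\eqref{it-acyclic}$\Rightarrow$\eqref{it-RC}. Rationally connected varieties are acyclic, and over $\C((t))$ they have rational points by \cite{GHS} and \cite[Th\'eor\`eme 7.5]{CT}. We conclude by \eqref{sss-AKE}.

\eqref{it-RC}$\Rightarrow$\eqref{it-C1}. This holds over every field of characteristic zero, by a theorem of Hogadi and Xu \cite[Corollary 1.5]{HX}.
\end{proof}

The two alternatives in \eqref{it-acyclic} exclude each other, by Lafon's example \cite{Lafon}.

\begin{cor}\label{cor-hahn}
A $p$-special field $k$ of characteristic zero has the equivalent properties of Theorem \ref{thm-euler} if and only if the Hahn series field $k((t^{\Z[1/p]}))$ is $C_1$.
\end{cor}
\begin{proof}
If this field is $C_1$, then $k$ satisfies $H_p$ by Proposition \ref{prop-residue}. Conversely, it is elementarily equivalent to $F_\cN$, with $\cN$ defined from $\Gamma=\Z[1/p]$ as in the proof of Theorem \ref{thm-main}. If $k$ satisfies $H_p$, it is therefore $C_1$ by Proposition \ref{prop-points} and Theorem \ref{thm-main}.
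\end{proof}

\begin{cor}\label{cor-transfer}
Let $K$ be a henselian valued field with residue field $k$ of characteristic zero. If $K$ is a counterexample to the $C_1$ conjecture, then its value group is divisible and $k$ is also a counterexample. In particular, the conjecture holds for all algebraic extensions of $\C(x)((t_1))\cdots((t_n))$.
\end{cor}
\begin{proof}
The value group is divisible by Theorem \ref{thm-main}, and $k$ is $C_1$ by Lemma \ref{lem-count}. If all rationally connected $k$-varieties had rational points, the same would be true over $K$, by \cite[Theorem 1.1.1]{Kartas}. The last assertion follows from \cite{GHS}, applied to the residue field.
\end{proof}

\sss We end by indicating the limits of the method. It does not prove the $C_1$ conjecture for arbitrary fields, and we have not treated positive residue characteristic. The proof of Theorem \ref{thm-euler} gives no control over the prime-to-$p$ part of the degree of the anisotropic form, and the non-divisibility of the value group is what makes this part irrelevant. Such control cannot come from Euler characteristics alone. Indeed, by the Noether--Lefschetz theorem there are plane sextic curves of index six over $\C(x)$, so that $\C(x)$ has a $2$-special algebraic extension that is $C_1$ but does not satisfy $H_2$. It would be interesting to know whether rational connectedness can be used to bound the full degree.

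\end{document}
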